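\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Reg}{{\mathcal R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\HH}{{\mathcal H}}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\supp{{\rm supp}\,}
\def\dist{{\rm dist}}

\title{Convexity, blowup sets and regularity of the free boundary in the porous medium equation in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study non-negative solutions of $u_t=\Delta u^m$, $m>1$, in $\R^d$, with no restriction on the growth or the shape of the data. We prove that the zero set of every ancient solution is convex in space-time. From this we deduce that the blowup sets produced by large initial data are exactly the complements of the open convex sets. A quantitative form of the same convexity gives a regularity theory for the free boundary at all times. Outside the initial support the free boundary is the graph $t=\theta(x)$ of a locally Lipschitz and semiconcave function, with universal bounds. It is $C^\infty$ away from the critical points of $\theta$, and these form a set of locally finite $(d-1)$-dimensional measure. If $d\le3$, the moving free boundary is $C^\infty$ at almost every time.
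\end{abstract}

\section{Introduction}

This paper is about non-negative solutions of the porous medium equation in the whole space,
\begin{equation}\label{pme}
u_t=\Delta u^m,\quad x\in\R^d,\ 0<t<T,\qquad u(x,0)=u_0(x),
\end{equation}
where $m>1$. One thinks of $u$ as the density of a gas whose pressure $v=\frac{m}{m-1}u^{m-1}$ satisfies
\begin{equation}\label{pressure}
v_t=(m-1)v\Delta v+|\nabla v|^2
\end{equation}
wherever it is positive. The optimal class of data has long been known \cite{AC,BCP,DK}: a non-negative measure $u_0$ is the initial trace of a solution, which is then unique, if and only if
$$
\sup_{R\ge1}\,R^{-d-\frac2{m-1}}\int_{|x|<R}\d u_0<\infty .
$$

If the mass at infinity is as large as this condition permits, the solution lives only for a finite time. For example, with $\beta=1/(d(m-1)+2)$, the pressures
$$
v=\frac{\beta|x|^2}{2(T-t)}\qquad\mbox{and}\qquad v=\frac{(x_1)_+^2}{2(m+1)(T-t)}
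$$
blow up, respectively, off a point and in a half space. For the linear heat equation, Robinson and Rodr\'{\i}guez-Bernal \cite{RR} found the general shape of such a blowup: the points at which a non-negative solution has a finite limit form a convex set, and each closed convex set occurs. Their proof uses the heat kernel to write the final profile as a Laplace transform. The same convexity is visible in Hamilton's inequality $D^2\log u\ge-I/2t$, see \cite{Ham}. For \eqref{pme} there is no kernel, and the classical substitute for Hamilton's inequality, due to Aronson and B\'enilan \cite{AB}, controls only the trace of $D^2v$.

At the other extreme, if $u_0$ vanishes on an open set then the gas invades this set at finite speed, behind a free boundary. Caffarelli and Friedman \cite{CF80} showed that the moving part of the free boundary is a H\"older continuous graph $t=\theta(x)$. For $d=1$ they had obtained much more, including a one-sided bound on its acceleration \cite{CF79}. For $d\ge2$ better regularity has been proved under additional hypotheses. If $u_0$ is compactly supported and non-degenerate, then the free boundary is Lipschitz \cite{CVW}, $C^{1,\alpha}$ \cite{CW} and in fact smooth \cite{Koch} once the gas has covered a ball containing $\supp u_0$. It is smooth for a short time if the data are smooth and non-degenerate \cite{DH}, and for all time under a further concavity assumption \cite{DHL}. Kienzler, Koch and V\'azquez \cite{KKV} proved that it is smooth wherever the solution is close to a planar travelling wave, and deduced eventual smoothness for all compactly supported data.

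These results leave out the intermediate times, during which fronts collide and holes close. Singularities do form then, and the speed of the front can become infinite \cite{AG,AA}. For general data in this regime we know of no improvement on the H\"older continuity of $\theta$, and of no bound on the size of the singular set.

Our aim is to show that the blowup set and the free boundary are governed by a single convexity property. It belongs to the \emph{potential} $U=\int^tu^m\,\d s$, for which
\begin{equation}\label{dual}
\Delta U=u,\qquad U_t=(\Delta U)^m
\end{equation}
in any region that is initially empty. We prove that if $u$ is an ancient solution that vanishes somewhere at each time, then
$$
U(x,t)=\int_{-\infty}^tu^m(x,s)\,\d s\quad\mbox{is a convex function of }(x,t).
$$
In particular the zero set of any ancient solution is convex (Theorem \ref{thm:ancient}).

As a first consequence, the convexity found in \cite{RR} does not depend on linearity. The set of points near which a solution of \eqref{pme} stays bounded as $t\to T$ is convex, and every open convex set arises in this way at the maximal existence time (Theorems \ref{thm:blowup} and \ref{thm:any}).

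Next, let $u_0$ be any continuous datum in the optimal class, and for $x\notin\supp u_0$ let $\theta(x)$ be the time at which the gas reaches $x$. We show in Theorem \ref{thm:semi} that
$$
|\nabla\theta|\le\frac{C\,\theta}{\dist(x,\supp u_0)},\qquad
D^2\theta\le\frac{C\,\theta}{\dist(x,\supp u_0)^2}\,I,
$$
where $C$ depends only on $m$ and $d$. This leads to a dichotomy (Theorem \ref{thm:dichotomy}): either $x$ is a critical point of the semiconcave function $\theta$, or the free boundary and the pressure are $C^\infty$ near $(x,\theta(x))$. The singular points form a set of locally finite $(d-1)$-dimensional measure, and this dimension is optimal. Finally, in dimensions $d\le3$ there are no singular points at almost every time (Theorem \ref{thm:size}). No compactness, concavity or non-degeneracy of the data is required.

Several ideas are borrowed from other problems. The potential is the analogue of the Baiocchi--Duvaut transform for the Stefan problem, and \eqref{dual} is the dual equation of \cite{V}. The route from convexity of global solutions to a dichotomy at the free boundary is that of Caffarelli \cite{C77} for the obstacle and Stefan problems. Regularity at almost every time for the Stefan problem in $\R^3$ is due to Figalli, Ros-Oton and Serra \cite{FRS}. Our study of the extreme value of $D^2U/\Delta U$ is modelled on White's convexity theorem for mean curvature flow \cite{W}. The difficulty here is that $\Delta U$ tends to zero at the free boundary, at an unknown rate, so it is not clear that this quotient is even bounded. Proving that it is (Proposition \ref{prop:hessian}) is the main new step.

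The plan of the paper is the following. Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:hessian} we bound the Hessian of the potential from below, and in Section \ref{sec:ancient} we treat ancient solutions. Section \ref{sec:blowup} determines the blowup sets, and Section \ref{sec:fb} deals with the free boundary. Section \ref{sec:ext} mentions related equations and some questions that we do not settle. Two lemmas from measure theory are proved in Appendix \ref{sec:app}.

\section{Non-negative solutions on $\R^d$}\label{sec:prelim}

By a \emph{solution} we always mean a continuous function $u\ge0$ that satisfies $u_t=\Delta u^m$ in the sense of distributions; $v$ denotes its pressure. A solution on $\R^d\times(-\infty,b)$ is called \emph{ancient}. We write $B_r=B(0,r)$, we use $\nabla$, $\Delta$ and $D^2$ for derivatives in $x$ only, and we set
$$
\beta=\frac1{d(m-1)+2},\qquad\kappa=d(m-1)\beta\in(0,1).
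$$
If $v$ is the pressure of a solution then so is
\begin{equation}\label{scaling}
\frac{\mu}{\lambda^2}\,v(x_0+\lambda x,t_0+\mu t),\qquad\lambda,\mu>0 .
\end{equation}
The following facts are due to \cite{AB,AC,BCP,CF80,DK,DF}; a full account is in \cite{V}.

\begin{theorem}\label{thm:known}
\begin{itemize}
\item[\rm(i)] Solutions are locally H\"older continuous, and $C^\infty$ where they are positive. A locally bounded family of solutions is locally equicontinuous.
\item[\rm(ii)] If two solutions on $\R^d\times(0,T)$ are ordered at some time, or have ordered initial traces, then they are ordered at all later times.
\item[\rm(iii)] Every solution on $\R^d\times(0,T)$ satisfies $\Delta v\ge-d\beta/t$ in the sense of distributions.
\item[\rm(iv)] If $0\le u_0\in C_c(\R^d)$ then \eqref{pme} has a solution for all $t>0$, continuous up to $t=0$. Its mass is constant, and its support is bounded on bounded time intervals.
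\end{itemize}
\end{theorem}

Part (iii) has some standard consequences.

\begin{lemma}\label{lem:harnack}
Let $u$ be a solution on $\R^d\times(0,T)$. Then
\begin{equation}\label{ly}
v_t\ge|\nabla v|^2-\kappa v/t\qquad\mbox{where }u>0,
\end{equation}
and for $x,y\in\R^d$, $0<s<t<T$ and $r>0$
\begin{align}
v(x,s)&\le\Big(\frac ts\Big)^\kappa\Big(v(y,t)+\frac{|x-y|^2}{4(t-s)}\Big),\label{harnack}\\
v(x,t)&\le C\Big(r^{-d}\int_{B(x,r)}u(y,t)\,\d y\Big)^{m-1}+\frac{Cr^2}{t}.\label{mean}
\end{align}
Ancient solutions satisfy \eqref{ly} and \eqref{harnack} with $0$ in place of $\kappa$.
\end{lemma}

\begin{proof}
Inequality \eqref{ly} follows from \eqref{pressure} and (iii). Move from $(x,s)$ to $(y,t)$ with constant velocity $w$. While $v>0$, the derivative of $\tau^\kappa v$ with respect to the time $\tau$ along this path is at least $\tau^\kappa(|\nabla v|^2+w\cdot\nabla v)\ge-t^\kappa|w|^2/4$. Integrating up to time $t$, or up to the first zero of $v$, gives \eqref{harnack}. The function $v(\cdot,t)+\beta|\cdot-x|^2/2t$ is non-negative and subharmonic, so its value at $x$ is at most a constant times its $L^q$ mean over $B(x,r)$, for any $q>0$. Taking $q=1/(m-1)$ gives \eqref{mean}. For an ancient solution we send the origin of time to $-\infty$.
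\end{proof}

In particular $t^\kappa v(x,t)$ is non-decreasing in $t$, so a point that is reached by the gas is never emptied again. We will also need two comparisons with paraboloids, the first of which goes back to \cite{CF80}.

\begin{lemma}\label{lem:barrier}
\begin{itemize}
\item[\rm(i)] Let $u$ be a solution in $B(x_0,r)\times(t_1,t_1+s)$, continuous on the closure. If $u(\cdot,t_1)=0$ and $v\le\beta r^2/2s$ on the lateral boundary, then $u(x_0,t)=0$ for $t_1\le t\le t_1+s$.
\item[\rm(ii)] If $(T-t)v(\cdot,t)\to0$ as $t\to T$, uniformly near $x_0$, then $u$ is bounded near $(x_0,T)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $a>0$ and $c\ge0$, the function $q=a(t)|x-y|^2+c(t)$ is a supersolution of \eqref{pressure} provided that
\begin{equation}\label{ode}
a'\ge2a^2/\beta,\qquad c'\ge2d(m-1)ac .
\end{equation}
If $v\le q$ on the parabolic boundary of a cylinder, then $v\le q$ inside. Indeed, on a compact time interval we can add $\eps\e^{Mt}$ to $c$ so that $q$ becomes a positive strict supersolution. At a first point of contact $v$ would be positive, hence smooth, and this is impossible.

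For (i) take $y=x_0$, $a=\beta/(2(t_1+s-t))$ and $c=0$.

For (ii) choose $r$ and $t_1$ such that $(T-t)v\le\beta r^2/2$ on $\overline{B(x_0,3r)}\times[t_1,T)$. We compare in $B(y,r)$, with $a=\beta/(2(T-t))$ and $c=M(T-t)^{-\kappa}$, where $M$ is large. This gives $v(y,t)\le M(T-t)^{-\kappa}$ for $|y-x_0|\le2r$. Now let $|y-x_0|\le r$ and compare again, with $a=Mr^{-2}(T-t)^{-\kappa}$. Since $\kappa<1$, the first condition in \eqref{ode} holds on some interval $[t_2,T)$, and $a$ is integrable. So we can take $c=M'\exp(2d(m-1)\int_{t_2}^ta)$ with $M'$ large, and this is bounded.
\end{proof}

Finally we state two deeper results. The first is a form of the weak Harnack inequality of Krylov and Safonov \cite{KS}; see \cite{IS} for viscosity supersolutions.

\begin{theorem}\label{thm:KS}
Let $\zeta\ge0$ be continuous on $B_1\times(-1,0]$ and a viscosity supersolution of $\zeta_t=a(x,t)\Delta\zeta$, where $a$ is continuous and $0<a_-\le a\le a_+$. If $\zeta\ge1$ on at least half of $B_{1/2}\times(-1,-1/2)$, then $\zeta(0,0)\ge\eta_0$, where $\eta_0>0$ depends only on $d$ and $a_\pm$.
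\end{theorem}

The second is the flatness theorem of \cite{KKV}. It is not used before Section \ref{sec:dich}.

\begin{theorem}\label{thm:KKV}
There exists $\eps_0=\eps_0(m,d)>0$ with the following property. Suppose that $(0,0)$ lies on the free boundary $\partial\{u>0\}$ of a solution, and that
$$
(x_d+t-\eps_0)_+\le v\le(x_d+t+\eps_0)_+\qquad\mbox{in }B_1\times[-1,0].
$$
Then in $B_{1/2}\times(-1/2,0)$ the free boundary is a $C^\infty$ hypersurface, $v$ is $C^\infty$ in $\{u>0\}$ up to this hypersurface, and $\nabla v\ne0$ on it.
\end{theorem}

\section{The potential: a lower bound for the Hessian}\label{sec:hessian}

In order to treat ancient solutions and the Cauchy problem together we introduce a class of local solutions. Given $N\ge1$ and $b\in\R$, we say that a solution in $B_2\times(-\infty,b)$ belongs to $\A(N,b)$ if $u(\cdot,t)$ has a zero in $B_2$ for each $t<b$, and
\begin{equation}\label{class}
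v(x,s)\le N\Big(v(y,t)+\frac{|x-y|^2}{t-s}\Big)\qquad\mbox{for }x,y\in B_2,\ s<t<b .
\end{equation}
The \emph{potential} of such a solution is
$$
U(x,t)=\int_{-\infty}^tu^m(x,s)\,\d s .
$$

\begin{lemma}\label{lem:U}
If $u\in\A(N,b)$ then
\begin{equation}\label{Uu}
0\le U\le C_0u,\qquad C_0=C_0(m,N),
\end{equation}
and $U_t=u^m$, $\Delta U=u$. The functions $U$, $\nabla U$ and $D^2U$ are continuous, and $U$ is $C^\infty$ in the set $\{u>0\}=\{U>0\}$.
\end{lemma}

\begin{proof}
Use \eqref{class} first with $y=x$, and then with $y$ a zero of $u(\cdot,t)$. This gives $v(x,t-\tau)\le16N\min\{v(x,t),1/\tau\}$. Since
$$
\int_0^\infty\min\{v,1/\tau\}^{\frac m{m-1}}\,\d\tau=m\,v^{\frac1{m-1}},
$$
we obtain \eqref{Uu}. We also see that the integral defining $U$ converges locally uniformly, and that $u(\cdot,s)\to0$ uniformly as $s\to-\infty$. Integrating the equation in time therefore gives $\Delta U=u$. As $u$ is H\"older continuous, the continuity of $\nabla U$ and $D^2U$ follows from the Schauder estimates. Where $u>0$ the function $(\Delta+\partial_t^2)U=u+(u^m)_t$ is smooth, and hence so is $U$.
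\end{proof}

The linearisation of \eqref{dual} about $U$ is the operator
$$
L=\partial_t-mu^{m-1}\Delta=\partial_t-(m-1)v\Delta .
$$
Let $\xi=(e,\sigma)\in\R^d\times\R$ and $\partial_\xi=e\cdot\nabla+\sigma\partial_t$. Differentiating \eqref{dual} in $\{u>0\}$ gives
\begin{equation}\label{L}
Lu^m=0,\qquad L\,\partial_\xi U=0,\qquad L\,\partial_\xi^2U=m(m-1)u^{m-2}(\partial_\xi u)^2\ge0 .
\end{equation}
From \eqref{pressure} and the identity $\partial_\xi u^m=u\,\partial_\xi v$ we also have, for smooth $\psi$,
\begin{gather}
Lv=|\nabla v|^2,\qquad L(u^m\psi)=u^m\big(L\psi-2m\nabla v\cdot\nabla\psi\big),\label{product}\\
\partial_\xi^2U=\partial_e^2U+u\big(2\sigma\,e\cdot\nabla v+\sigma^2v_t\big).\label{xixi}
\end{gather}

The next lemma exploits the fact that $u$ is a strictly concave function of $u^m$, which solves the linearised equation. It shows that a subsolution can be almost tangent to a multiple of $u$ only where both stay large on a good part of the past. The degeneracy of $L$ plays no role in it.

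\begin{lemma}\label{lem:growth}
There exists $\eta=\eta(m,d)>0$ with the following property. Let $u$ be a solution, let $u_*=u(x_0,t_0)>0$ and $v_*=v(x_0,t_0)$, and suppose that $u$ is defined in
$$
Q=B(x_0,r)\times\big(t_0-r^2/v_*,\,t_0\big].
$$
Let $z$ be a classical solution of $Lz\le0$ in $Q\cap\{u>0\}$ such that, for some $\rho>0$,
\begin{equation}\label{tangent}
z(x_0,t_0)=\rho u_*\qquad\mbox{and}\qquad z\le(1+\eta)\rho\,u\quad\mbox{in }Q\cap\{u>0\}.
\end{equation}
Then the inequalities $v\ge v_*/2$ and $z\ge\rho u_*/2$ hold on at least half of
$$
Q^-=B(x_0,r/2)\times\big(t_0-r^2/v_*,\,t_0-r^2/2v_*\big).
$$
\end{lemma}

\begin{proof}
Set $H=(u/u_*)^m$, and let $\ell(H)=1+(H-1)/m$ be the tangent to $H^{1/m}$ at $H=1$. In $Q\cap\{u>0\}$ the function
$$
\zeta=(1+\eta)\ell(H)-\frac{z}{\rho u_*}
$$
satisfies
$$
L\zeta\ge0,\qquad\zeta\ge\ell(H)-H^{1/m}\ge0,\qquad\zeta(x_0,t_0)=\eta .
$$
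On $[0,\infty)$ the function $\ell(H)-H^{1/m}$ is convex and vanishes only at $H=1$. So there is $c=c(m)\in(0,1/4)$ such that $\zeta<c$ implies $v_*/2<v<2v_*$ and $\ell(H)>3/4$, and therefore also $z>\rho u_*/2$.

Let $\bar\zeta=\min\{\zeta,c\}$ where $u>0$, and $\bar\zeta=c$ where $u=0$. This function is continuous in $Q$, since it equals $c$ wherever $v\le v_*/2$. It is a viscosity supersolution of
$$
\bar\zeta_t=(m-1)\,\bar v\,\Delta\bar\zeta,\qquad\bar v=\min\{\max\{v,v_*/2\},2v_*\}.
$$
Indeed, in the open set $\{\bar\zeta<c\}$ we have $\bar v=v$, and at every other point $\bar\zeta$ attains its maximum. When $Q$ is rescaled to $B_1\times(-1,0]$, the coefficient lies between $(m-1)/2$ and $2(m-1)$. If $\bar\zeta=c$ on half of $Q^-$, Theorem \ref{thm:KS} gives $\eta\ge c\eta_0$. It is therefore enough to take $\eta=c\eta_0/2$.
\end{proof}

We can now prove the basic estimate. We work with second differences, for which \eqref{Uu} gives an a priori bound.

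\begin{proposition}\label{prop:hessian}
There exists $K=K(m,d,N)$ such that every $u\in\A(N,b)$ satisfies
$$
D^2U\ge-Ku\,I\qquad\mbox{in }\big(\overline{B_1}\times(-\infty,b)\big)\cap\{u>0\}.
$$
\end{proposition}

\begin{proof}
Fix $y$ with $0<|y|<1/4$, and for $x\in B_{7/4}$ put
$$
z(x,t)=\frac{2U(x,t)-U(x+y,t)-U(x-y,t)}{|y|^2}.
$$
If $\tilde U$ and $\tilde u$ denote translates of $U$ and $u$, then by the convexity of $s\mapsto s^m$
$$
L(\tilde U-U)=\tilde u^m-u^m-mu^{m-1}(\tilde u-u)\ge0 .
$$
Hence $Lz\le0$. Also, by \eqref{Uu},
\begin{equation}\label{apriori}
z\le2C_0|y|^{-2}u .
\end{equation}

\noindent{\it Step 1.} Let $K$ be large, depending only on $m$, $d$ and $N$. Suppose that $x_0\in B_{3/2}$, that $u(x_0,t_0)>0$, and that $\rho:=(z/u)(x_0,t_0)\ge K$. We claim that $z/u>(1+\eta)\rho$ at some point of $\{u>0\}$ with $|x-x_0|<\rho^{-1/4}$ and $t\le t_0$.

If not, Lemma \ref{lem:growth} applies with $r=\rho^{-1/4}$, and in its notation
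\begin{equation}\label{below}
\frac1{|Q^-|}\int_{Q^-}|z|\ge\frac{\rho u_*}4 .
\end{equation}
On the other hand, if $t\le t_0-r^2/2v_*$ then \eqref{class} gives $v(\cdot,t)\le3Nv_*$ in $B(x_0,r)$. By \eqref{Uu}, both $U$ and $\Delta U$ lie between $0$ and $Cu_*$ there. The interior $W^{2,2}$ estimate for the Laplacian now yields
$$
r^{-d}\int_{B(x_0,3r/4)}|D^2U(x,t)|\,\d x\le Cu_*r^{-2}=Cu_*\rho^{1/2}.
$$
By \eqref{apriori} we have $|y|\le(2C_0/\rho)^{1/2}\le r/4$. Since $-z$ is an average of translates of a second derivative of $U$, by vectors of length at most $|y|$, the mean of $|z|$ over $Q^-$ is at most $Cu_*\rho^{1/2}$. For large $K$ this contradicts \eqref{below}.

\noindent{\it Step 2.} Increase $K$ so that $K^{-1/4}\sum_{j\ge0}(1+\eta)^{-j/4}<1/2$. Suppose that $z/u\ge K$ at a point with $|x|\le1$. Then Step 1 can be repeated indefinitely without leaving $B_{3/2}$, and it produces points at which $z/u\ge(1+\eta)^jK$ for every $j$. This contradicts \eqref{apriori}. So $z<Ku$ wherever $|x|\le1$ and $u>0$. As $K$ does not depend on $y$, we may let $y\to0$ along any direction.
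\end{proof}

\section{The potential: convexity for ancient solutions}\label{sec:ancient}

The estimate in Proposition \ref{prop:hessian} is invariant under dilations, so for an ancient solution it holds everywhere. A second application of Lemma \ref{lem:growth} then removes the constant.

\begin{theorem}\label{thm:ancient}
Let $u$ be a solution on $\R^d\times(-\infty,b)$, where $b\le\infty$.
\begin{itemize}
\item[\rm(i)] If $u(\cdot,t)$ has a zero for each $t<b$, then $U=\int_{-\infty}^tu^m\,\d s$ is a finite convex function of $(x,t)$.
\item[\rm(ii)] In all cases the set $\{(x,t):\ u(x,t)=0\}$ is convex.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $b'<b$. By Lemma \ref{lem:harnack}, a zero of $u(\cdot,b')$ is a zero at all earlier times, and $R^{-2/(m-1)}u(Rx,t)$ belongs to $\A(1,b')$ for all large $R$. This dilation does not change $D^2U/u$. Hence $D^2U\ge-Ku\,I$ throughout $\{u>0\}$.

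Fix $\xi=(e,\sigma)$ with $|e|\le1$ and let $z=-\partial_\xi^2U$, so that $Lz\le0$ by \eqref{L}. Since $v_t\ge|\nabla v|^2$, identity \eqref{xixi} gives $z\le(K+1)u$. Suppose that the supremum of $z/u$ over $\{u>0\}$ is positive. It is finite, so we can choose $(x_0,t_0)$ and $\rho>0$ for which \eqref{tangent} holds for every $r$. By Lemma \ref{lem:growth}, $v\ge v_*/2$ somewhere in $Q^-$. But if $u(x_1,t_0)=0$, then Lemma \ref{lem:harnack} shows that in $Q^-$
$$
v(x,t)\le\frac{|x-x_1|^2}{4(t_0-t)}\le\frac{(r/2+|x_0-x_1|)^2}{2r^2}\,v_* ,
$$
and the right-hand side tends to $v_*/8$ as $r\to\infty$. This is a contradiction.

So $\partial_\xi^2U\ge0$ in $\{U>0\}$ for every $\xi$. On each line, $U$ is continuous, non-negative, and locally convex where it is positive. It is therefore convex.

(ii) If the zero set is not empty, let $b_1$ be the supremum of the times that occur in it. By (i) its part in $\{t<b_1\}$ is the convex set $\{U=0\}$. Since $u$ is non-decreasing in $t$, the whole zero set is the closure of this part in $\R^d\times(-\infty,b)$.
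\end{proof}

\begin{example}
Let $f\ge0$ solve $\Delta f=f^{1/m}$ in $\R^d$ and vanish at some point. Then $u=((m-1)|t|)^{-1/(m-1)}f^{1/m}$ is a solution for $t<0$, and $U(\cdot,t)$ is a positive multiple of $f$. Hence $f$ is convex.
\end{example}

Thus for separable solutions we recover the known convexity of global solutions of the Alt--Phillips equation, see \cite{WY}.

\section{Finite-time blowup}\label{sec:blowup}

Let $u$ be a solution on $\R^d\times(0,T)$ with $T<\infty$. Since $t^\kappa v$ is non-decreasing, the limit $v(x,T)=\lim_{t\to T}v(x,t)$ exists in $[0,\infty]$. We set
$$
F=\{x:\ v(x,T)<\infty\},\qquad\Reg=\{x:\ u\mbox{ is bounded near }(x,T)\}.
$$
We call the open set $\Reg$ the regular set of $u$, and its complement the blowup set.

\begin{theorem}\label{thm:blowup}
The regular set $\Reg$ is the interior of the convex hull of $F$. In particular it is convex, and if it is not empty then $\Reg\subset F\subset\overline\Reg$.
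\end{theorem}

\begin{proof}
Since $\Reg$ is an open subset of $F$, one inclusion is clear. For the other we may assume that $F\ne\emptyset$. Take any sequence $\mu_j\to0^+$ and consider the pressures $v_j(x,t)=\mu_jv(x,T+\mu_jt)$, defined for $-T/\mu_j<t<0$. By \eqref{harnack}, for each $y\in F$,
$$
v_j(x,t)\le\Big(\frac T{T+\mu_jt}\Big)^\kappa\Big(\mu_jv(y,T)+\frac{|x-y|^2}{4|t|}\Big).
$$
So a subsequence converges locally uniformly to the pressure of an ancient solution, which vanishes on $F\times(-\infty,0)$. By Theorem \ref{thm:ancient} it vanishes at time $-1$ on the convex hull of $F$. As the sequence was arbitrary, $(T-t)v(\cdot,t)\to0$ uniformly on compact subsets of this hull. The conclusion follows from Lemma \ref{lem:barrier} (ii).
\end{proof}

Convexity is the only restriction. To see this we send in a sequence of ever faster fronts from infinity, each of which stops just short of the chosen set at time $T$.

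\begin{theorem}\label{thm:any}
Let $T>0$ and let $G\subset\R^d$ be open and convex; the cases $G=\emptyset$ and $G=\R^d$ are allowed. Then there is a solution, continuous on $\R^d\times[0,T)$, which cannot be continued beyond time $T$ and for which $\Reg=G$.
\end{theorem}

\begin{proof}
Let $G_n$ be increasing compact convex subsets of $G$ whose interiors cover $G$. Choose points $z_n\notin G_n$. If $G\ne\R^d$ we do this so that $z_n$ visits each point of a countable dense subset of $\R^d\setminus G$ infinitely often. Starting from $u^{(0)}=0$, we construct solutions $u^{(n)}$ with data in $C_c(\R^d)$ such that
\begin{itemize}
\item[(a)] $u^{(n)}\ge u^{(n-1)}$, with equality in $B_n\times[0,(1-1/n)T]$;
\item[(b)] $\int_{G_n}(u^{(n)}-u^{(n-1)})(x,t)\,\d x\le2^{-n}$ for $0\le t\le T$;
\item[(c)] $v^{(n)}(z_n,T)>n(1+|z_n|^2)$.
\end{itemize}

Suppose that $u^{(n-1)}$ is given. Choose a unit vector $e$ and $\eps>0$ such that $(x-z_n)\cdot e\le-3\eps$ on $G_n$. For $R>0$ let $w$ be the Barenblatt solution with pressure
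$$
\frac\beta{2(t+1)}\Big((R+\eps)^2\Big(\frac{t+1}{T+1}\Big)^{2\beta}-|x-z_n-Re|^2\Big)_+ ,
$$
and let $u^{(n)}$ have initial datum $u^{(n-1)}(\cdot,0)+w(\cdot,0)$. By comparison $u^{(n)}\ge\max\{u^{(n-1)},w\}$, so (c) holds for large $R$.

For $t\le T$ the function $w$ vanishes within distance $2\eps$ of $G_n$, and the integral of $u^{(n)}-w\ge0$ equals the mass of $u^{(n-1)}$. It follows from \eqref{mean} that $u^{(n)}\le M$ within distance $\eps$ of $G_n$ for $T/2\le t\le T$, where $M$ does not depend on $R$.

Fix $t'\in(T/2,T)$. As $R\to\infty$, the support of $w(\cdot,t)$ leaves every bounded set, uniformly for $t\le t'$. So for large $R$ the supports of $w$ and $u^{(n-1)}$ are disjoint up to time $t'$, and until then $u^{(n)}=u^{(n-1)}+w$ by uniqueness. Let $\varphi\ge0$ be a smooth function equal to $1$ on $G_n$ and supported within distance $\eps$ of it. The integral $\int(u^{(n)}-u^{(n-1)})\varphi\,\d x$ vanishes for $t\le t'$, and by the equation it is at most $M^m\|\Delta\varphi\|_{L^1}(T-t')$ for $t'\le t\le T$. We obtain (a) and (b) by taking first $t'$ close to $T$, and then $R$ large.

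By (a) the sequence is eventually constant on compact subsets of $\R^d\times[0,T)$, so its limit $u$ is a solution. By (b) the integrals $\int_{G_n}u(x,t)\,\d x$ are bounded for $t<T$, and hence $G\subset\Reg$ by \eqref{mean}. By (c), $v(z,T)=\infty$ on a dense subset of $\R^d\setminus G$, and hence $\Reg\subset G$. Finally, if $u$ could be continued beyond $T$ then \eqref{harnack} would give $v(x,T)\le C(1+|x|^2)$, contrary to (c).
\end{proof}

The case $G=\R^d$ gives solutions that cease to exist without blowing up at any point. For the heat equation this behaviour was observed in \cite{RR}.

\section{Behaviour of the free boundary}\label{sec:fb}

In this section $u$ is a solution on $\R^d\times(0,T)$, with $T\le\infty$, which is continuous up to $t=0$ and has $u_0\not\equiv0$. Any non-zero solution is of this kind after an arbitrarily small shift in time. For $x$ in the open set $\Omega=\R^d\setminus\supp u_0$ we define
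$$
\delta(x)=\dist(x,\supp u_0),\qquad\theta(x)=\sup\{t\in[0,T):\ u(x,t)=0\}.
$$
Thus, for $t<T$, we have $u(x,t)>0$ exactly when $t>\theta(x)$. The \emph{arrival time} $\theta$ is positive by Lemma \ref{lem:barrier} (i). It is finite, since otherwise we could let $t\to\infty$ in \eqref{harnack} and obtain $u\equiv0$. The only part of the free boundary that does not lie over $\Omega$ is the part that is still waiting at its initial position.

\subsection{Semiconcavity of the arrival time}

We begin with a Harnack inequality for $\theta$.

\begin{lemma}\label{lem:theta}
There exists $c_0=c_0(m,d)\in(0,1/2)$ such that $\theta(y)\ge c_0\theta(x)$ whenever $x\in\Omega$ and $|y-x|\le\delta(x)/2$.
\end{lemma}

\begin{proof}
By \eqref{scaling} we may assume that $x=0$ and $\delta(0)=\theta(0)=1$. Then \eqref{harnack} gives $v(y,s)\le s^{-\kappa}$ for $|y|\le1$ and $s\le1/2$. Suppose that $u(\cdot,s)=0$ in $\overline{B_R}$, where $R\le1$ and $s\le1/4$. Lemma \ref{lem:barrier} (i) shows that $u(\cdot,2s)=0$ in $\overline{B_{R-r(s)}}$, with $r(s)=(2s^{1-\kappa}/\beta)^{1/2}$. Since $u$ is locally bounded up to $t=0$, the same lemma shows that $u(\cdot,s)=0$ in $\overline{B_{3/4}}$ for all small $s$. It now suffices to choose $c_0$ so that $\sum_{j\ge1}r(2^{-j}c_0)\le1/4$.
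\end{proof}

To study $\theta$ near a given point of $\Omega$, we move this point to the origin and use \eqref{scaling} to arrange that
\begin{equation}\label{normal}
\delta(0)=8,\qquad\theta(0)=1 .
\end{equation}
Then $c_0\le\theta\le1/c_0$ in $B_2$, by two applications of Lemma \ref{lem:theta}. Let $b=\sup_{B_2}\theta$, and extend $u$ by zero to $B_2\times(-\infty,0)$. Since $u=0$ in $B_2$ for $t\le c_0$, it follows from \eqref{harnack} that $u\in\A(c_0^{-2},b)$.

Proposition \ref{prop:hessian} now bounds $D^2U$ from below by a multiple of $-u$. We improve this to a multiple of $-u^m=-U_t$, which is much smaller near the free boundary.

\begin{proposition}\label{prop:matrix}
Assume \eqref{normal}. There exists $C_1=C_1(m,d)$ such that, for every $\xi=(e,\sigma)$ with $|e|=1$,
$$
\partial_\xi^2U\ge-C_1(1+\sigma^2)\,U_t\qquad\mbox{in }\big(B_{1/2}\times(0,b)\big)\cap\{u>0\}.
$$
\end{proposition}

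\begin{proof}
We work in the set where $|x|\le1$, $t<b$ and $u>0$; there $t>c_0$. Put
$$
z=-\partial_\xi^2U-\frac{dm\beta}{c_0}\,\sigma^2u^m .
$$
Then $Lz\le0$ by \eqref{L}. Since $\kappa uv=dm\beta u^m$, we deduce from \eqref{xixi}, \eqref{ly} and Proposition \ref{prop:hessian} that $z\le(K+1)u$.

Let $\varphi=(1-|x|^2)^2$, so that $|\nabla\varphi|^2\le16\varphi$ and $\Delta\varphi\ge-4d$, and let $w=v+\varphi$. Using \eqref{product} and then $v\le w$, we find
\begin{align*}
\frac{w^2}{u^m}\,L\Big(\frac{u^m}w\Big)
&=-|\nabla v|^2+(m-1)v\Delta\varphi-2(m-1)\frac vw|\nabla w|^2+2m\nabla v\cdot\nabla w\\
&\ge|\nabla v|^2+(4-2m)\nabla v\cdot\nabla\varphi-2(m-1)|\nabla\varphi|^2+(m-1)v\Delta\varphi\\
&\ge-\big((m-2)^2+2(m-1)\big)|\nabla\varphi|^2-4d(m-1)v\ \ge\ -Mw,
\end{align*}
where $M=M(m,d)$. Therefore
$$
\Psi=\frac{m(K+1)}{m-1}\,\e^{Mt}\,\frac{u^m}{v+\varphi}
$$
satisfies $L\Psi\ge0$. On $|x|=1$ we have $\Psi\ge(K+1)u\ge z$. At points where $u=0$ the upper limit of $z-\Psi$ is at most zero, because $z\le(K+1)u$. The weak maximum principle gives $z\le\Psi$. Since $\varphi\ge9/16$ in $B_{1/2}$ and $t\le1/c_0$, the result follows.
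\end{proof}

This is a one-sided bound on the curvature of the level sets of $U$, and it passes to the free boundary.

\begin{theorem}\label{thm:semi}
The arrival time is locally Lipschitz and locally semiconcave in $\Omega$. There is a constant $C=C(m,d)$ such that, in the sense of distributions,
\begin{equation}\label{semi}
|\nabla\theta|\le C\,\frac\theta\delta,\qquad D^2\theta\le C\,\frac\theta{\delta^2}\,I\qquad\mbox{in }\Omega .
\end{equation}
\end{theorem}

\begin{proof}
The estimates are invariant under \eqref{scaling}, so it is enough to prove them in $B_{1/4}$ under the normalisation \eqref{normal}. For $0<b'<b$, $\eps>0$ and $x\in B_{1/2}$ let
$$
\theta_\eps(x)=\max\{t\le b':\ U(x,t)\le\eps\}.
$$
Since $U_t>0$ where $U>0$, this function is continuous, and it is smooth in the open set $\{\theta_\eps<b'\}$. There we differentiate $U(x,\theta_\eps(x))=\eps$ twice in a unit direction $e$, and obtain
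$$
\partial_\xi^2U+U_t\,\partial_e^2\theta_\eps=0,\qquad\xi=(e,\partial_e\theta_\eps).
$$
By Proposition \ref{prop:matrix}, $\partial_e^2\theta_\eps\le C_1(1+(\partial_e\theta_\eps)^2)$. So $f_\eps=-\exp(-C_1\theta_\eps)$ satisfies $D^2f_\eps\le C_1^2I$ in $\{\theta_\eps<b'\}$, and at all other points $f_\eps$ attains its maximum. Thus $f_\eps$ is touched from above at every point by a smooth function with Hessian at most $C_1^2I$. It follows that $f_\eps-C_1^2|x|^2/2$ is concave in $B_{1/2}$.

Letting $\eps\to0$ and then $b'\to b$, we obtain the same property for $f=-\exp(-C_1\theta)$. As $|f|\le1$, the function $f$ is Lipschitz in $B_{1/4}$ with a constant that depends only on $m$ and $d$. Finally, $\theta=-C_1^{-1}\log(-f)$ is a smooth increasing function of $f$, and $c_0\le\theta\le1/c_0$. Both bounds therefore pass to $\theta$.
\end{proof}

In particular, over the open set $\Omega_T=\{x\in\Omega:\ \theta(x)<T\}$ the free boundary is the Lipschitz graph $t=\theta(x)$. The first estimate in \eqref{semi} says that a front which has travelled a distance $\delta$ in time $t$ has speed at least $\delta/Ct$.

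\subsection{Smooth versus singular points}\label{sec:dich}

We call $x_0\in\Omega_T$ a \emph{smooth point} if, near $(x_0,\theta(x_0))$, the free boundary is a $C^\infty$ hypersurface, $v$ is $C^\infty$ up to it, and $\nabla v\ne0$ on it. The remaining points form the \emph{singular set} $\Sigma$, which is relatively closed in $\Omega_T$.

Since $\theta$ is semiconcave, its superdifferential $P=\partial^+\theta(x_0)$ is non-empty, compact and convex, and
\begin{equation}\label{cone}
\frac{\theta(x_0+rx)-\theta(x_0)}r\to\theta_P(x):=\min_{p\in P}\,p\cdot x\qquad\mbox{as }r\to0,
\end{equation}
locally uniformly in $x$. We first show that a moving free boundary cannot have a corner. As in \cite{CW}, the idea is to enlarge a cone of monotonicity.

\begin{lemma}\label{lem:cone}
Let $P\subset\R^d$ be non-empty, compact and convex, with $0\notin P$. Suppose that a solution on $\R^d\times\R$ has zero set $Z=\{t\le\theta_P(x)\}$. Then $P$ is a single point $p$, and the pressure is $(t-p\cdot x)_+/|p|^2$.
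\end{lemma}

\begin{proof}
In this proof $u$, $v$ and $U$ refer to the solution in the statement. Since $0\notin P$, there is a vector $e_0$ with $\theta_P(e_0)>0$. So $Z$ meets every time slice, and $U$ is convex by Theorem \ref{thm:ancient}. Fix $e\in\R^d$ and let $\xi=(e,\theta_P(e))$. The convex function $U$ vanishes on the ray $\{s\xi:\ s\ge0\}$, and so it is non-increasing along every parallel line. Thus $g=-\partial_\xi U$ is continuous and non-negative, and $Lg=0$ in $\{u>0\}$.

\noindent{\it Step 1.} We show that $g$ has a zero in $\{u>0\}$. Suppose not. Let $\Lambda=\max_P|p|$ and $Q=\overline{B_1}\times[-\Lambda,1]$, so that the base of $Q$ lies in $Z$. Put
$$
\psi=v+\eps-2\eps|x|^2-C_2\eps^2(t+\Lambda),\qquad C_2=4d(m-1)+16m^2,
$$
where $\eps>0$ is so small that $C_2\eps(1+\Lambda)\le1/4$. In $Q\cap\{0<v<\eps\}$ we have, by \eqref{product},
$$
u^{-m}L(u^m\psi)=-(2m-1)|\nabla v|^2+8m\eps\,x\cdot\nabla v+4d(m-1)\eps v-C_2\eps^2\le0 .
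$$
On the compact set $Q\cap\{v\ge\eps\}$ the function $g$ is positive, so $g\ge cu^m\psi$ there for some $c>0$. This inequality also holds where $u=0$. It holds where $|x|=1$ and $v\le\eps$ too, since there $\psi\le0$. By the maximum principle it holds throughout $Q$.

Now $\psi\ge\eps/4$ in the part of $Q$ where $|x|\le1/2$. Hence $g\ge c'U_t$ near the origin, with $c'=c\eps/4$. In other words, $U$ is non-increasing there in the direction $\xi+(0,c')$. Since $U(0,0)=0$, the point $s(e,\theta_P(e)+c')$ belongs to $Z$ for small $s>0$. This is false.

\noindent{\it Step 2.} Let $g$ vanish at a point of $\{u>0\}$ at time $t_1$. The set $\{u(\cdot,t_1)>0\}$ is the union of the half spaces $\{p\cdot x<t_1\}$, $p\in P$. All of these contain $-se_0$ for large $s$, so it is connected. Every earlier point of $\{u>0\}$ is joined to it by a vertical segment in $\{u>0\}$. By the strong maximum principle, $g=0$ in $\{u>0\}$ for $t\le t_1$. Also $g=0$ on $Z$, where $U$ attains its minimum. So each translate of $u$ along $\xi$ agrees with $u$ at sufficiently negative times, and hence at all times by Theorem \ref{thm:known} (ii).

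In particular $-\xi$ lies on the boundary of $Z$, that is, $\theta_P(-e)=-\theta_P(e)$. As $e$ is arbitrary, $P=\{p\}$, and $U$ is a function of $s=t-p\cdot x$ alone. Then \eqref{dual} reads $u=|p|^2(u^m)'$, which gives $v'=1/|p|^2$ for $s>0$.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
A point $x_0\in\Omega_T$ is smooth if and only if $0\notin\partial^+\theta(x_0)$.
\end{theorem}

\begin{proof}
At a smooth point \eqref{pressure} gives $v_t=|\nabla v|^2>0$, so $\theta$ is differentiable and $\nabla\theta=-\nabla v/v_t\ne0$.

Conversely, suppose that $0\notin P=\partial^+\theta(x_0)$, and consider the pressures
$$
v_r(x,t)=r^{-1}v\big(x_0+rx,\theta(x_0)+rt\big).
$$
Their arrival times $\theta_r$ converge to $\theta_P$, by \eqref{cone}. Since $\theta_P$ is not bounded above, for each $t$ there is a point $y$ such that $v_r(y,t)=0$ for all small $r$. By \eqref{harnack} the $v_r$ are locally bounded in $\R^d\times\R$. Along a sequence $r\to0$ they therefore converge locally uniformly to the pressure $V$ of a solution, and $V=0$ in $\{t\le\theta_P(x)\}$.

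We check that $V(x,t)>0$ when $t>\theta_P(x)$. Let $\Lambda>\max_P|p|$ and let $\sigma>0$ be small. For small $r$ the function $v_r$ vanishes in $\overline{B(x,\sigma)}$ at time $\theta_P(x)-\Lambda\sigma$, and it is positive at $x$ at time $\theta_P(x)+\Lambda\sigma$. By Lemma \ref{lem:barrier} (i), its maximum over $\partial B(x,\sigma)$ between these two times is at least $\beta\sigma/4\Lambda$. The same is then true of $V$, and Lemma \ref{lem:harnack} gives
$$
V(x,t)\ge\frac{\beta\sigma}{4\Lambda}-\frac{\sigma^2}{4(t-\theta_P(x)-\Lambda\sigma)},
$$
which is positive for small $\sigma$.

Lemma \ref{lem:cone} now shows that $V$ is a planar travelling wave. After a rotation and a change of the unit of time we have $V=(x_d+t)_+$. Both $v_r\to V$ and $\theta_r\to-x_d$ locally uniformly. So for some small $r$ the hypothesis of Theorem \ref{thm:KKV} holds for $v_r$ about the free boundary point $(-e_d/4,\theta_r(-e_d/4))$. This point is close to $(-e_d/4,1/4)$, so the cylinder in which the theorem gives smoothness contains the origin.
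\end{proof}

\subsection{The size of the singular set}

At a singular point semiconcavity forces the vacuum to disappear quickly, while the continuity of the pressure prevents a ball from being filled so fast. The vacuum must therefore be thin.

\begin{lemma}\label{lem:flat}
Let $B\subset\Omega_T$ be a closed ball. There exist $M,r_0>0$ and $\alpha\in(0,1)$ such that
\begin{equation}\label{quadratic}
|\theta(x)-\theta(y)|\le M|x-y|^2\qquad\mbox{for }x,y\in\Sigma\cap B,
\end{equation}
and such that, for $x_0\in\Sigma\cap B$ and $r\le r_0$, the set
$$
\big(\Sigma\cup\{u(\cdot,\theta(x_0))=0\}\big)\cap B(x_0,r)
$$
lies within distance $Mr^{1+\alpha}$ of a hyperplane.
\end{lemma}

\begin{proof}
Choose $M_1$ so that $\theta-M_1|x|^2$ is concave in a slightly larger open ball $B'$, whose closure lies in $\Omega_T$. If $x_0\in\Sigma\cap B'$ then, by Theorem \ref{thm:dichotomy}, the concave function
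$$
f(x)=\theta(x)-\theta(x_0)-M_1|x-x_0|^2
$$
has its maximum over $B'$ at $x_0$. This gives \eqref{quadratic} in $B'$, with constant $M_1$. It follows that for $x_0\in\Sigma\cap B$ and small $r$ the set in the statement is contained in the convex set
$$
W=\{x\in B(x_0,r):\ f(x)\ge-2M_1r^2\}.
$$
On $W$ we have $-2M_1r^2\le\theta-\theta(x_0)\le M_1r^2$.

Suppose that $\overline{B(y,\sigma)}\subset W$. Let $t_1=\theta(x_0)-2M_1r^2$ and $s=4M_1r^2$. Then $u(\cdot,t_1)=0$ in this ball, while $u(y,t_1+s)>0$. Since $v$ is locally H\"older continuous, with exponent $\alpha$ say, we have $v\le Cs^\alpha$ in $\overline{B(y,\sigma)}\times[t_1,t_1+s]$. Lemma \ref{lem:barrier} (i) gives $\beta\sigma^2/2s<Cs^\alpha$, that is, $\sigma\le Cr^{1+\alpha}$. The width of a convex set is at most a dimensional multiple of its inradius, and the result follows.
\end{proof}

In particular, the vacuum has density zero at each singular point. We write $\Sigma_t=\Sigma\cap\{\theta=t\}$ for the singular set at time $t$, and $\HH^s$ for Hausdorff measure.

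\begin{theorem}\label{thm:size}
\begin{itemize}
\item[\rm(i)] The set $\Sigma$ has locally finite $\HH^{d-1}$ measure in $\Omega_T$.
\item[\rm(ii)] If $d\le3$ then $\Sigma_t=\emptyset$ for almost every $t$. If $d=2$, the exceptional times form a set of Hausdorff dimension at most $1/2$.
\item[\rm(iii)] If $d\ge4$ then $\Sigma_t$ has locally finite $\HH^{d-3}$ measure in $\Omega_T$ for almost every $t$.
\end{itemize}
\end{theorem}

\begin{proof}
It is enough to consider the compact set $E=\Sigma\cap B$, with $B$ as in Lemma \ref{lem:flat}. By that lemma and Lemma \ref{lem:cover}, there is a sequence $r_j\to0$ such that $E$ is the union of at most $Cr_j^{1-d}$ pieces of diameter at most $r_j$. This proves (i), and also (ii) for $d=1$.

By \eqref{quadratic}, $\theta$ maps each piece into an interval of length $Mr_j^2$. For $d=2$ this gives $\HH^{1/2}(\theta(E))<\infty$. For $d=3$ the set $\theta(E)$ is null by Lemma \ref{lem:sard}. For $d\ge4$, let $n_j(t)$ be the number of these intervals that contain $t$. Then $\int n_j(t)r_j^{d-3}\,\d t\le C$. By Fatou's Lemma, $\liminf_jn_j(t)r_j^{d-3}<\infty$ for almost every $t$, which gives (iii).
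\end{proof}

\begin{example}
Let the initial pressure be $(|x_1|-1)_+$. Then $v=(|x_1|-1+t)_+$ for $t\le1$, so that $\theta=1-|x_1|$ and $\Sigma=\{x_1=0\}$.
\end{example}

Thus $\theta$ need not be differentiable, and the dimension in part (i) cannot be lowered.

\section{Related equations and remaining questions}\label{sec:ext}

Some other equations reduce to \eqref{pme} by a change of variables. If $w$ solves \eqref{pme} and $\lambda\ne0$, then
$$
\e^{\lambda t}\,w\Big(x,\frac{\e^{\lambda(m-1)t}-1}{\lambda(m-1)}\Big)\qquad\mbox{and}\qquad
\e^{dt}\,w\big(\e^tx,\beta(\e^{t/\beta}-1)\big)
$$
solve, respectively, $u_t=\Delta u^m+\lambda u$ and $u_t=\Delta u^m+{\rm div}(xu)$. These transformations are smooth, and they act on each time slice by a dilation. So the convexity of the regular set and the bounds on the singular set carry over to the transformed solutions.

Three questions are left open. Theorem \ref{thm:blowup} does not decide which boundary points of $\Reg$ have a finite limit, so we do not know whether $F$ itself is convex, as it is for the heat equation. We do not know whether $\Sigma_t$ is empty for almost every $t$ when $d\ge4$. Finally, our method depends on the convexity of the equation for the potential, and we do not know of a substitute for the $p$-Laplacian.

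\appendix
\section{Two auxiliary results}\label{sec:app}

In this appendix $E\subset\R^d$ is a compact set with the following property, for some $M,r_0>0$ and $\alpha\in(0,1)$: whenever $x\in E$ and $r\le r_0$, the set $E\cap B(x,r)$ lies within distance $Mr^{1+\alpha}$ of a hyperplane.

\begin{lemma}\label{lem:cover}
There are a constant $C$ and a sequence $r_j\to0$ such that $E$ can be covered by $Cr_j^{1-d}$ sets of diameter at most $r_j$.
\end{lemma}

\begin{proof}
Let $\eps=\alpha/3$, so that $(1+\eps)^2<1+\alpha$. By a tile of size $a$ we mean an isometric copy of $[0,a]^{d-1}\times[0,a^{1+\eps}]$. Let $R$ be a tile of small size $a$, and put $a'=a^{1+\eps}$. By hypothesis, $E\cap R$ lies in a slab of thickness $(a')^{1+\eps}$ centred on a hyperplane $\Pi$.

Divide $\Pi$ into cubes of side $a'$. Those that meet the orthogonal projection of $R$ lie within distance $Ca'$ of the projection of its base. The latter is a convex set of $(d-1)$-volume at most $a^{d-1}$ and of diameter at most $Ca$. So these cubes have total volume at most $a^{d-1}(1+Ca^\eps)$, and $E\cap R$ is covered by at most $(a/a')^{d-1}(1+Ca^\eps)$ tiles of size $a'$.

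Start from a finite cover by tiles of small size $a_0$, and let $a_{j+1}=a_j^{1+\eps}$. Since $\prod_j(1+Ca_j^\eps)$ converges, $E$ is covered by $Ca_j^{1-d}$ tiles of size $a_j$. We take $r_j=\sqrt d\,a_j$.
\end{proof}

The planar case of the next lemma is the density argument behind the endpoint form of Sard's theorem, cf.\ \cite{Bates}.

\begin{lemma}\label{lem:sard}
Let $d=3$, and let $f\colon E\to\R$ satisfy $|f(x)-f(y)|\le M|x-y|^2$. Then $f(E)$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Suppose first that $E$ lies in a plane. Covering by discs shows that subsets of zero area have null images. Let $x\in E$ be a density point and let $n\ge1$. If $y\in E$ is close enough to $x$, then each disc of radius $|x-y|/n$ centred on the segment $[x,y]$ meets $E$. So $x$ and $y$ are joined by a chain in $E$ with $n$ steps of length at most $3|x-y|/n$, and $|f(x)-f(y)|\le9M|x-y|^2/n$. By Vitali's covering lemma, the image of the set of density points has outer measure at most $C/n$. Hence $|f(E)|=0$.

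In general, we claim that
$$
\omega(r):=\sup_{x\in E}\,r^{-2}\big|f\big(E\cap\overline{B(x,r)}\big)\big|\to0\qquad\mbox{as }r\to0 .
$$
Take any $x_i\in E$ and $s_i\to0$, and consider the compact sets
$$
\Gamma_i=\Big\{\Big(\frac{y-x_i}{s_i},\frac{f(y)-f(x_i)}{s_i^2}\Big):\ y\in E,\ |y-x_i|\le s_i\Big\}\subset\overline{B_1}\times[-M,M].
$$
A subsequence converges in the Hausdorff metric. The limit is the graph, over a compact subset of a plane, of a function that satisfies the same inequality as $f$. Its range is a compact null set, by the first part of the proof. Any neighbourhood of this range contains the projection of $\Gamma_i$ onto $\R$ for large $i$ in the subsequence. This proves the claim. Lemma \ref{lem:cover} now gives $|f(E)|\le C\omega(r_j)\to0$.
\end{proof}

\end{document}
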